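# A power saving in the area bound for free boundary minimal surfaces in the unit three-ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an embedded free boundary minimal surface in the Euclidean unit three-ball, of genus $g$ and with $b$ boundary components, has area at most $C(g+b)^{1-\delta}$, where $C$ and $\delta>0$ are absolute constants. Hence the linear bound of Fraser and Li is never of the right order for large topology. No symmetry is assumed. The proof rests on a monotonicity formula for the relative tilt of the sheets of a minimal surface, with constants independent of the number of sheets.

## 1. Introduction

Many embedded free boundary minimal surfaces in the unit ball $\mathbb B^3$ are now known. Kapouleas and Li [KL] obtained examples of high genus by desingularizing the union of the critical catenoid and the equatorial disk, and Ketover [Ke] found similar ones by min-max. Karpukhin, Kusner, McGrath and Stern [KKMS] realized every orientable topological type. All these surfaces have bounded area. The disc stackings of Carlotto, Schulz and Wiygul [CSW] show that the area can be arbitrarily large, at the price of a large topology.

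Less is known about the constraints which every such surface obeys. Choi and Wang [CW] bounded the area of an embedded minimal surface in $\mathbb S^3$ linearly by its genus, an estimate which underlies the compactness theorem of Choi and Schoen [CS]. Fraser and Li [FL] proved the free boundary analogue: in $\mathbb B^3$ the area is at most $2\pi(g+b)$. Combining their eigenvalue estimate with one of Kokarev [Ko] gives the bound $8\pi(g+1)$. In genus zero McGrath and Zou [MZ] found the sharp bound $4\pi$.

The linear bounds come from upper bounds for the first Steklov eigenvalue, whose order is optimal among abstract surfaces [CGR]. This leaves the following.

**Question.** *Can the area of embedded free boundary minimal surfaces in $\mathbb B^3$ grow linearly with their topology?*

The answer is negative, by a power. The following is a consequence of Theorem 6.1.

**Theorem 1.1.** *There are absolute constants $\delta>0$ and $C$ such that every compact, properly embedded free boundary minimal surface $\Sigma\subset\mathbb B^3$, of genus $g$ and with $b$ boundary components, satisfies*
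$$\operatorname{area}(\Sigma)\le C\,(g+b)^{1-\delta}.$$

**Corollary 1.2.** *For $\Sigma$ as above the following hold.*

*(i). The Morse index of $\Sigma$ is at least $c\operatorname{area}(\Sigma)^{1+\delta}$, where $c>0$ is absolute.*

*(ii). The first Steklov eigenvalue satisfies $\sigma_1|\partial\Sigma|\le C(g+b)^{1-\delta}$. In particular, if $b=1$ and $g$ is large, then $\Sigma$ does not maximize $\sigma_1|\partial\Sigma|$ in its topological type.*

The exponent we obtain is not claimed to be optimal, and we do not compute $\delta$. Lawson's surfaces $\xi_{k,k}\subset\mathbb S^3$ [L] suggest that the true order is $(g+b)^{1/2}$, which we do not prove. We also do not know whether $b$ can be removed from the statement.

The idea of the proof is as follows. A surface of large area has many sheets. Where they are nearly parallel, their distances approximate a positive Jacobi field, whereas the ball contains no stable free boundary minimal surface. The sheets must therefore be joined by many handles.

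To quantify this we consider a smoothed density $W(x,r)$ and a tilt $X(x,r)$, which compares the tangent plane at $x$ with those within distance about $r$. The integral $\int_\Sigma XW^{\eta-1}$ tends to a multiple of the total curvature as $r\to0$. We show that it decreases in $r$ up to a quartic error, and that the convexity of the ball makes it lose at least $\eta^{-1}\operatorname{area}(\Sigma)^{1+\eta}$. The error is essentially caused by pairs of sheets which are about to cross. Embeddedness forces such sheets to bend, and this lets us absorb the error when $\eta$ is small.

Several ingredients have well known ancestors. The use of inversion at the boundary is as in Grüter and Jost [GJ]. Lemma 3.5 uses the integration by parts behind Hutchinson's curvature varifolds [H], telescoped over scales in the spirit of [CET]. The final absorption is a form of Widman's hole filling [Wi]. For closed surfaces, Song [So] introduced a decomposition into sheeted and non-sheeted parts, and Caniato [Ca] proved comparisons between topology, index and area.

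### Organization of the presentation

In section 2 we define the density, the tilt, and the gain $G$. In section 3 we define the error $F$ and estimate the twisting of the sheets. In section 4 we prove the monotonicity formula, which bounds $G$ by $F$ and the total curvature. In section 5 we bound $F$ by a small multiple of $G$ and the total curvature. In section 6 we prove the main theorem.

### Notations and conventions

Throughout, $\Sigma$ is as in Theorem 1.1, $\mathcal A$ is its area, and $A$ is its second fundamental form. Recall that $\Sigma$ is connected [FL] and $\mathcal A\ge\pi$ [FS]. For Lipschitz $h$ we have
$$\int_{\partial\Sigma}h=\int_\Sigma\big(2h+\langle\nabla h,x\rangle\big),\qquad\text{in particular }|\partial\Sigma|=2\mathcal A. \tag{1.3}$$

Let $y^*=y/|y|^2$, let $\Sigma^*$ be the image of $\Sigma\setminus\{0\}$ under this inversion, and let $\hat\Sigma=\Sigma\cup\Sigma^*$. This is an embedded $C^{1,1}$ surface without boundary. Its mean curvature vector $H$ vanishes on $\Sigma$ and equals $-4|y|^{-2}\langle y,\nu\rangle\nu$ on $\Sigma^*$. Integrals without a domain are over $y\in\hat\Sigma$. For compactly supported $Z$,
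$$\int\operatorname{div}_{\hat\Sigma}Z=-\int\langle H,Z\rangle. \tag{1.4}$$

We put $\hat\Sigma_0=\hat\Sigma\cap\{|x|\le3/2\}$. We write $\nu_y$ for a unit normal, $P_y=\nu_y\otimes\nu_y$ and $T_y=I-P_y$. For $x,y\in\hat\Sigma$ we use
$$\xi=y-x,\quad s=|\xi|^2,\quad\gamma=|\nu_x\times\nu_y|,\quad z_x=\langle\xi,\nu_x\rangle,\quad z_y=\langle\xi,\nu_y\rangle .$$

We have a parameter $\eta\in(0,\frac1{100}]$ and we put $\beta=1-\eta$. **Constants never depend on $\Sigma$ or $\eta$**, including those implicit in $\lesssim$, $\approx$ and $O(\cdot)$.

Let $\theta(x,t)=t^{-2}|\hat\Sigma\cap B(x,t)|$ for $t<1$, and $\theta(x,t)=\mathcal A$ for $t\ge1$. By the classical monotonicity formula [Si], $\theta(x,t)\lesssim\theta(x,t')$ for $t\le t'$ and $|x|\le2$. Also $\theta(x,t)\gtrsim1$ on $\hat\Sigma_0$.

Finally, $\psi$ is a fixed smooth nonincreasing function, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

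## 2. Densities and tilts

**Definition 2.1.** For $0<r\le1$ let $\kappa=r^{10}(r^2+s)^{-6}$, with primes denoting $\partial_s$, and let $\varphi=\psi(|\xi|/\rho_0)$. We define the following functions of $(x,r)$:
$$W=\int\kappa\varphi+C_0\mathcal Ar^{10},\qquad X=\int\gamma^2|\kappa'|\varphi,\qquad D_0=\int z_y^2|\kappa'|\varphi,\qquad D=r\partial_rW+C_1r^2W .$$
The constants $\rho_0\le\frac1{100}$ and $C_0,C_1\ge1$ are fixed in Lemma 2.3.

Terms in which a derivative falls on $\varphi$ contribute $O(\mathcal Ar^{10})$. The function $W$ is defined for all $|x|\le2$, and
$$W(x,r)\approx\sum_{j\ge0}2^{-10j}\theta(x,2^jr),\qquad W(x',r)\lesssim\Big(1+\frac{|x-x'|}r\Big)^{12}W(x,r). \tag{2.2}$$
Hence $W(x,r)\lesssim W(x,r')\lesssim\mathcal A$ for $r\le r'$. Note also that $W/r^{10}$ is nonincreasing in $r$, and that $W\to\pi/5$ on $\hat\Sigma_0$ as $r\to0$.

**Lemma 2.3.** *Given $\epsilon_0>0$, we can fix $\rho_0,C_0,C_1$ so that the following hold on $\hat\Sigma_0$.*

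*(i). $(2-\epsilon_0)D_0\le D\approx D_0+r^2W+\mathcal Ar^{10}\lesssim W\lesssim D+\theta(x,r)$.*

*(ii). $\int(r^2+s)\kappa\varphi\le\epsilon_0D$.*

*(iii). The tangential gradient satisfies*
$$|\nabla W|\le2\int\gamma|z_y||\kappa'|\varphi+4(\epsilon_0XD)^{1/2}+O(\mathcal Ar^{10}).$$
*In particular $|\nabla W|^2\lesssim(X+W)D$.*

*Proof.* For $f=f(s)$ we have $\operatorname{div}_{\hat\Sigma}(f\xi)=2(sf)'-2f'z_y^2$. Let $S$ be the integral in (ii).

Take $f=(r^2+s)\kappa\varphi$, for which $(sf)'\le-4f+5r^2\kappa\varphi$. Then (1.4) gives
$$S\le C(r^2W+\rho_0^2D_0)+C(\rho_0)\mathcal Ar^{10}$$
for $r\le\rho_0$. For $r\ge\rho_0$ this is trivial.

Taking $f=\kappa\varphi$ and using $r\partial_r\kappa=-2(s\kappa)'$, we obtain
$$r\partial_r\int\kappa\varphi=2D_0+O\big((D_0S)^{1/2}\big)+O(\mathcal Ar^{10}).$$
Choosing $\rho_0$ small and then $C_0,C_1$ large gives (ii) and all of (i) but the last inequality. That one follows from $r\partial_r\kappa\ge4\kappa-6\kappa\mathbf 1_{s\le r^2}$.

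For (iii) apply (1.4) to $\kappa\varphi a$, where $a$ is a unit vector tangent at $x$. This gives
$$\partial_aW=-2\int\kappa'\varphi\, z_y\langle\nu_y,a\rangle+\int\kappa\varphi\langle H,a\rangle+O(\mathcal Ar^{10}).$$
Here $|\langle\nu_y,a\rangle|\le\gamma$, and $\int\gamma\kappa\varphi\le(XS)^{1/2}$. $\square$

We fix $\epsilon_0$ to be a small absolute constant, as needed in Proposition 4.8. By a *scale* we mean a number $t=2^{-j}t_0$, where $j\ge0$ and $t_0=10^{-4}\rho_0$.

**Definition 2.4.** Let $V=\int\gamma^2\min(z_x^2,z_y^2)\kappa''\varphi$. We define the *gain* $G$ and the weight $w$ by
$$G=\int_0^1\!\!\int_\Sigma W^{-\beta}\Big(V+\frac{XD}W\Big)\frac{dr}r+\frac{\mathcal A^{1+\eta}}\eta,\qquad w(x,t)=\int_0^t\Big(\frac rt\Big)^{10}W(x,r)^{-\beta}\,\frac{dr}r .$$

Since $\hat\Sigma$ is embedded and $C^{1,1}$, the function $X$ is bounded and $V,D$ are $O(r^2)$, with bounds depending on $\Sigma$. So $G$ is finite.

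**Lemma 2.5.** *There is an absolute $\Lambda_0$ such that each of the following is $\lesssim G$. The sums are over all scales.*

*(i).* $\displaystyle\int_0^1\!\!\int_{\hat\Sigma_0}W^{-\beta}\Big(\frac XW+1\Big)D\,\frac{dr}r$.

*(ii).* $\displaystyle\sum_t\int_{\hat\Sigma_0}w(x,t)\,\frac DW(x,t)\,t^{-4}\int_{B(x,400t)}(\gamma^2+t^2)$.

*(iii).* $\displaystyle\sum_t\int_{\hat\Sigma_0}w(x,t)\,t^{-6}\int_{B(x,400t)}\gamma^2z_x^2\,\mathbf 1\big\{|z_x|\ge\Lambda_0|\xi|(\gamma+|\xi|)\big\}$.

*Proof.* We have $W^{-\beta}D=\eta^{-1}r\partial_rW^\eta+C_1r^2W^\eta$, so $\int_0^1W^{-\beta}D\,dr/r\lesssim\mathcal A^\eta/\eta$.

The inversion changes $\gamma$ by $O(|\xi|)$, and it changes $z_x,z_y$ by a bounded factor and by $O(s)$. Hence for $x\in\Sigma^*$ we have $W(x)\approx W(x^*)$, $X(x)\lesssim X(x^*)+W(x^*)$ and, by 2.3.ii, $D(x)\lesssim D(x^*)$. This proves (i).

Let $\lambda=(r/t)^{10}W^{-\beta}$. Integrating $r\partial_r\lambda\ge(10-D/W)\lambda$ gives
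$$10\,w(x,t)\le W(x,t)^{-\beta}+\int_0^t\lambda\frac DW\frac{dr}r .$$
The part of the last integral over $[t/2,t]$ is $\gtrsim(W^{-\beta}D/W)(x,t)$. Since $D\lesssim W$, we conclude that $w\cdot(D/W)(x,t)\lesssim\int_0^t\lambda\,(D/W)\,dr/r$. Now (ii) follows from (i) and
$$\sum_{t\ge r}(r/t)^{10}t^{-4}\mathbf 1_{|\xi|\le400t}\lesssim|\kappa'|\varphi .$$

For the pairs in (iii), the quantities $z_x$, $z_y$ and their counterparts for $(x^*,y^*)$ are all comparable. The analogous sum with $t^{-6}$ is $\lesssim\kappa''\varphi$. So (iii) is bounded by the $V$-term of $G$ and by (i). $\square$

## 3. Cells and the twisting of the sheets

### Cells

**Definition 3.1.** For each scale $t$ fix a maximal $t$-separated subset of $\{|q|\le1+2t_0\}$. A *cell* is a pair $Q=(q,t)$ with $q$ in this subset. For each scale we fix a smooth partition of unity $\{\zeta_Q\}$ on that ball, with $\operatorname{supp}\zeta_Q\subset B(q,2t)$ and $|\nabla\zeta_Q|\lesssim1/t$.

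We call $Q$ a *boundary cell* if $\operatorname{dist}(q,\partial\mathbb B^3)\le3t$. Let $Q^+=\hat\Sigma\cap B(q,100t)$. For a boundary cell we enlarge $Q^+$ by its image under the inversion. In all cases $Q^+\subset B(q,200t)$. We ignore cells for which $Q^+$ is empty.

The *frame* $n_Q$ is a unit vector minimizing $\int_{Q^+}|\nu\times n|^2$. For a boundary cell we minimize only among vectors parallel or perpendicular to $q$.

Let $\|\cdot\|_k$ denote the $L^k$ norm for the normalized area measure of $Q^+$. For every unit vector $n$,
$$\|\nu\times n_Q\|_k\lesssim\|\nu\times n\|_k+t\qquad(k=2,\ \tfrac72). \tag{3.2}$$
Indeed, for a boundary cell the reflection of $n$ across $q^\perp$ fits $\nu$ as well as $n$ does, up to a constant factor and $O(t)$. So $n$ is that close to an allowed direction. This gives the case $k=2$, and the other case follows by the triangle inequality.

**Definition 3.3.** We put
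$$\theta_Q=t^{-2}|Q^+|,\qquad W_Q=W(q,t),\qquad\rho_Q=W_Q/\theta_Q\gtrsim1,\qquad e_Q=t+\|\nu\times n_Q\|_{7/2},$$
$$w_Q(\theta)=W_Q^{-\beta}\min\big(\log(2+W_Q/\theta),\,1/\eta\big),\qquad w_Q=w_Q(\theta_Q),$$
$$F_Q=w_Q\theta_Q^2e_Q^4,\qquad F=\sum_QF_Q .$$

Note that $w_Q\theta_Q\lesssim\mathcal A^\eta$, and that $w_Q(\theta)\theta^{2/3}$ is increasing in $\theta$ up to a constant factor. For small $t$ we have $e_Q=O(t)$ with a constant depending on $\Sigma$, so $F$ is finite.

**Lemma 3.4.** *(i). If $\Omega\subset\hat\Sigma\cap B(q,3t)$ has area $\theta t^2$, then $\big(|\Omega|^{-1}\int_\Omega w(\cdot,t)^7\big)^{1/7}\lesssim w_Q(\theta)$.*

*(ii). If $x\in Q^+$ and $\theta(x,t)\lesssim\theta_Q$, then $w(x,t)\gtrsim w_Q$.*

*Proof.* Write $r=\sigma t$. Covering by $O(\sigma^{-3})$ balls shows that $E_\sigma=\{x\in\Omega:\theta(x,r)\le\theta\sigma^2\}$ has area $\lesssim\sigma|\Omega|$.

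Everywhere in $\Omega$ we have $\sigma^{10}W(x,r)^{-\beta}\lesssim\sigma^{10\eta}W_Q^{-\beta}$. Off $E_\sigma$ it is also $\lesssim\sigma^8\theta^{-\beta}$. The minimum of these two bounds has integral $\lesssim w_Q(\theta)$ against $d\sigma/\sigma$. By Minkowski's inequality the sets $E_\sigma$ contribute $\lesssim W_Q^{-\beta}\int_0^1\sigma^{1/7}d\sigma/\sigma$. This proves (i).

For (ii) use $W(x,r)\lesssim\theta_Q+\sigma^{10}W_Q$, and integrate over those $\sigma$ with $\sigma^{10}\ge\min(\frac12,\rho_Q^{-1})$. $\square$

### The twist

The next lemma expresses that the tangent planes, averaged at any scale, form an almost integrable plane field.

**Lemma 3.5.** *There are numbers $b_Q\ge0$ with*
$$\sum_Qw_Q\theta_Q^{2/3}b_Q^{4/3}\lesssim F$$
*and with the following property. If $x\in\Sigma\cap\operatorname{supp}\zeta_Q$, and $f$ is supported in $B(x,t)$ with $|f|+t|\nabla f|\le1$, then*
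$$\Big|\int\langle\nu,n_Q\rangle\det(\nu,\nabla f,n_Q)\Big|\lesssim t\,b_Q .$$

*Proof.* Put $I(f;a,a')=\int\langle\nu,a\rangle\det(\nu,\nabla f,a')$ and $I(f;n)=I(f;n,n)$.

*Step 1: Changing the frame.* Let $n,n'$ be unit vectors with $\langle n,n'\rangle\ge0$, and let $p=|\nu\times n|+|\nu\times n'|$. By bilinearity,
$$I(f;n)-I(f;n')=I(f;n-n',n+n')\pm\int\operatorname{div}_{\hat\Sigma}(f\,n\times n').$$
We have $|\langle\nu,n-n'\rangle|\lesssim p^2$, $|\nu\times(n+n')|\le p$ and $|\langle\nu,n\times n'\rangle|\lesssim p^2$. So by (1.4),
$$|I(f;n)-I(f;n')|\lesssim\int\big(|\nabla f|\,p^3+|f|\,p^2\big). \tag{3.6}$$
Moreover, Stokes' theorem for the form $f\langle\nu,n\rangle\langle n,dy\rangle$ gives $|I(f;n)|\lesssim\int|f||A||\nu\times n|^2$.

*Step 2: Choosing frames.* Consider the cells $Q'=(q',\tau)$ with $\tau\le t/16$ for which $\operatorname{supp}\zeta_{Q'}$ meets $\hat\Sigma\cap B(q,3t)$. To each one assign a cell $Q_*=(q_*,t_*)$ maximizing $\theta_{Q_*}/t_*^{10}$. The competitors are $Q$ itself and the cells with $\tau\le t_*\le t/16$ and $|q_*-q'|\le10t_*$.

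Let $\mathcal S$ consist of $Q$ and the cells so assigned. We write $\theta_*,e_*,n_*,\rho_*,w_*$ for the data of $Q_*$. Then $Q_*^+\subset Q^+$. Maximality and (2.2) give $\rho_*\lesssim\rho_Q+\log(t/t_*)$. Since also $W_Q^\eta\lesssim(t/t_*)^{10\eta}W_{Q_*}^\eta$, we obtain
$$w_Q\theta_Q\lesssim(t/t_*)^{1/4}\,w_*\theta_* . \tag{3.7}$$

*Step 3: Telescoping.* Let $I_\tau=\sum_{Q'}I(f\zeta_{Q'};n_*)$, summed over the cells of scale $\tau$. As $\tau\to0$ we have $t_*\to0$ uniformly, so $I_\tau\to0$ by the last estimate of Step 1.

Compare $I(f;n_Q)$ with $I_{t/16}$, and $I_\tau$ with $I_{\tau/2}$, by applying (3.6) to $f$ times the products of the two partitions. This gives
$$|I(f;n_Q)|\lesssim t\theta_Qe_Q^3+\sum_{Q'}\frac1\tau\int_{\operatorname{supp}\zeta_{Q'}}\big(|\nu\times n_*|+t_*\big)^3 .$$

A cell $Q'$ assigned to $Q_*$ has $\theta_{Q'}\le\theta_*(\tau/t_*)^{10}$. So those of scale $\tau$ together cover a fraction $\lesssim(\tau/t_*)^9$ of $Q_*^+$. By Hölder's inequality they contribute $\lesssim t_*\theta_*e_*^3(\tau/t_*)^{2/7}$, which is summable in $\tau$. We may therefore take
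$$b_Q=\sum_{Q_*\in\mathcal S}(t_*/t)\,\theta_*e_*^3 .$$

*Step 4: Summing.* At a fixed scale $t_*$ we have $\sum\theta_*\lesssim\theta_Q(t/t_*)^2$. Hölder's inequality, first at each scale and then over the scales, gives
$$b_Q^{4/3}\lesssim\theta_Q^{1/3}\sum_{\mathcal S}(t_*/t)^{7/12}\theta_*e_*^4 .$$
By (3.7), $w_Q\theta_Q^{2/3}b_Q^{4/3}\lesssim\sum_{\mathcal S}(t_*/t)^{1/3}F_{Q_*}$. Each $Q_*$ occurs for boundedly many $Q$ of each scale, which completes the proof. $\square$

## 4. The monotonicity formula

### Two identities

**Lemma 4.1.** *For $x\in\Sigma$,*
$$\Delta_\Sigma W=r\partial_rX+\int\big(2\gamma^2z_y^2\kappa''+\mathcal R\big)\varphi+\int\langle H,Z\rangle+O(\mathcal Ar^{10}),$$
*where*
$$\mathcal R=4\kappa''\big(\langle\xi,T_y\nu_x\rangle^2-\tfrac12\gamma^2|T_y\xi|^2\big),\qquad Z=2\kappa'\varphi\,(2z_x\nu_x-\xi).$$

*Proof.* Since $\Sigma$ is minimal, the Laplacian of $\kappa$ in $x$ is $4\kappa'+4\kappa''|T_x\xi|^2$. We add $\operatorname{div}_{\hat\Sigma}Z+\langle H,Z\rangle$, whose integral in $y$ vanishes.

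Apart from $\langle H,Z\rangle$ and the cutoff, the sum is $4\gamma^2(\kappa'+\kappa''|\xi_\Pi|^2)$, where $\xi_\Pi$ is the projection of $\xi$ to the span of $\nu_x$ and $\nu_y$. Now use
$$\gamma^2|\xi_\Pi|^2=\gamma^2z_y^2+\langle\xi,T_y\nu_x\rangle^2,\qquad r\partial_r|\kappa'|=4\kappa'+2s\kappa''. \qquad\square$$

**Lemma 4.2.** *For $x\in\partial\Sigma$ the outward conormal derivative of $W$ is*
$$-r\partial_rW+O\Big(\int_\Sigma\big(|\langle y,\nu_y\rangle|+|\xi|\big)\kappa\varphi+\mathcal Ar^{10}\Big).$$

*Proof.* Let $h=1-|y|^2$. The derivative of $\kappa$ is $\kappa'(s)(s+h)$. Pair each $y\in\Sigma$ with $y^*$, for which $|x-y^*|^2=s/(1-h)$ and the area factor is $(1-h)^{-2}$. The pair contributes
$$\kappa'(s)(s+h)+\kappa'\big(\tfrac s{1-h}\big)\frac{s-h}{(1-h)^3}=2s\kappa'-h^2f'+O(|\xi|\kappa),\qquad f=s\kappa'+2\kappa .$$

The field $hf\varphi\,y$ vanishes on $\partial\Sigma$. Since $2\langle\xi,y\rangle=s-h$, its divergence is $(-2f-h^2f')\varphi$, up to errors of the stated kind. So the conormal derivative is
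$$\int_\Sigma(2s\kappa'+2f)\varphi=-2\int_\Sigma r\partial_r\kappa\,\varphi$$
up to such errors. Pairing $y$ with $y^*$ once more identifies this with $-r\partial_rW$. $\square$

### Admissible errors

For $r\le t_0$ we decompose the kernel into shells,
$$\kappa\varphi=\sum_{t\ge r}(r/t)^{10}k_{r,t}+O(r^{10}),$$
where the remainder is $O(r^{10})$ together with its derivatives. We use the cutoff $\psi(|\xi|/t)$ at the smallest scale $t\ge r$, and $\psi(|\xi|/t)-\psi(2|\xi|/t)$ at the others. Thus $k=k_{r,t}(s)$ is supported in $\{|\xi|\le t\}$ and $|\partial_s^jk|\lesssim t^{-2-2j}$. For $r>t_0$ everything belongs to the remainder.

For a cell $Q=(q,t)$ let $\Omega=\hat\Sigma\cap B(q,3t)$ and $\theta_\Omega=t^{-2}|\Omega|$. Let
$$p_y=t+\sum_{Q'}|\nu_y\times n_{Q'}|,$$
summed over the boundedly many cells $Q'$ with scale in $[t/4,t]$ and $|q'-q|\le4t$. Let $e_\Omega$ be the normalized $L^{7/2}$ norm of $p$ on $\Omega$. Each $Q'^+$ contains $\Omega$, so
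$$w_Q(\theta_\Omega)\theta_\Omega^2e_\Omega^4\lesssim\sum_{Q'}F_{Q'}. \tag{4.3}$$

We next measure the height of a pair using the normal at its less tilted point. Given $(x,y,r)$, let $\tau$ be the smallest scale with $\tau\ge\max(r,|\xi|)$. Let $n$ be the frame of a cell of scale $\tau$ whose cutoff is positive at $x$. Put $\tilde z=|z_x|$ if $|\nu_x\times n|\le|\nu_y\times n|$. Put $\tilde z=|z_y|$ otherwise, and also if there is no such scale.

If $x\in\operatorname{supp}\zeta_Q$ and $\xi\in\operatorname{supp}k_{r,t}$, then $\tau\in[t/4,t]$, and so
$$\big|\tilde z-|\langle\xi,n_Q\rangle|\big|\lesssim t\min(p_x,p_y),\qquad\big|\tilde z-|z_y|\big|\lesssim tp_y,\qquad\gamma\,\big|\tilde z-|z_y|\big|\lesssim tp_y^2 . \tag{4.4}$$

Let $\tilde V=\int\gamma^2\tilde z^2\kappa''\varphi\ge V$, and let $\tilde G\ge G$ be defined as $G$ is, with $\tilde V$ in place of $V$. To measure concentration near the boundary we put
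$$\mathcal A(d)=|\Sigma\cap\{|x|\ge1-d\}|,\qquad\Xi=\max_{0<d\le1}\frac{\mathcal A(d)}{\mathcal A\,d^{3/4}}\ge1 .$$
We call a quantity *admissible* if for every $\epsilon>0$ its absolute value is at most $\epsilon\tilde G+C_\epsilon(F+\Xi\mathcal A^{1+\eta})$.

**Lemma 4.5.** *The integrals of $\mathcal Ar^{10}W^{-\beta}\,dr/r$ over $\Sigma$ and over $\partial\Sigma$ are admissible. So is*
$$\sum_Q\int_0^t\!\!\int_{\Sigma\cap\Omega}(r/t)^{10}\,W^{-\beta}\,E\;\frac{dr}r$$
*for each of the following choices of $E$.*

*(E1). $t^{-4}\int_{\xi\in\operatorname{supp}k}p_xp_y(p_x+p_y)(p_x+p_y+\tilde z/t)\,dy$, for $x\in\operatorname{supp}\zeta_Q$.*

*(E2). $t^{-2}\theta_\Omega e_\Omega^4$.*

*(E3). $t^{-2}p_xb_Q$.*

*(E4). $t^{-1}\theta_\Omega(p_x+e_\Omega)$, for boundary cells only.*

*(E5). $|\nabla\log W|\,\theta_\Omega(e_\Omega^2/t+p_x)$.*

*Proof.* Covering by balls of radius $r$ gives $\int_\Sigma W^{-1}\lesssim r^{-1}$. By (1.3), also $\int_{\partial\Sigma}W^{-1}\lesssim r^{-2}$. Since $W^{-\beta}\lesssim\mathcal A^\eta/W$, the first claim follows.

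When $E$ does not depend on $r$, the integration in $r$ produces the weight $w(x,t)$. We then use Hölder's inequality with Lemma 3.4.i and (4.3). This bounds (E2), and the terms $p_x^ip_y^{4-i}$ $(1\le i\le3)$ of (E1), by $CF$.

For (E3) we get
$$w_Q(\theta_\Omega)\theta_\Omega e_\Omega b_Q\lesssim w_Q(\theta_\Omega)\theta_\Omega^2e_\Omega^4+w_Q\theta_Q^{2/3}b_Q^{4/3},$$
and Lemma 3.5 applies.

For (E4) we get $w_Q(\theta_\Omega)\theta_\Omega^2\,te_\Omega$, and $te_\Omega\le e_\Omega^4+t^{4/3}$. The last term sums to
$$\lesssim\mathcal A^\eta\sum_tt^{-2/3}\mathcal A(Ct)\lesssim\Xi\mathcal A^{1+\eta}.$$

For (E5) note that $\sum_Q(r/t)^{10}\theta_\Omega\mathbf 1_\Omega(x)\lesssim W(x,r)$. By Cauchy–Schwarz the sum over $Q$ is at most
$$\epsilon\frac{|\nabla W|^2}W+C_\epsilon\sum_Q(r/t)^{10}\theta_\Omega\big(e_\Omega^4/t^2+p_x^2\big)\mathbf 1_\Omega .$$
The first term is controlled by 2.3.iii and 2.5.i. The second is bounded by $C_\epsilon F$ as before, because $e_\Omega\ge t$.

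It remains to treat the term of (E1) containing $\tilde z$. By (4.4) and $p_y\lesssim p_x+\gamma$, its integrand is
$$\lesssim\epsilon\,\gamma^2\tilde z^2/t^2+\epsilon\,p_x^2z_y^2/t^2+C_\epsilon p_x^2p_y^2 .$$
The first term sums to $\lesssim\epsilon\tilde V$, and the third was treated above. For the second, (3.2) gives
$$p_x^2\,\theta(x,t)\lesssim t^{-2}\int_{B(x,400t)}(\gamma^2+t^2),$$
and 2.3.i gives
$$t^{-4}\int_{B(x,t)}z_y^2\lesssim\min\big(\theta(x,t),D(x,t)\big)\lesssim\theta(x,t)\frac DW(x,t).$$
So this term contributes $\lesssim\epsilon G$ by 2.5.ii. $\square$

We will also use the following consequence of (1.3), valid for boundary cells:
$$\int_{\partial\Sigma\cap B(q,2t)}W^{-\beta}\lesssim\int_{\Sigma\cap\Omega}W^{-\beta}\Big(1+|T_xx|\big(t^{-1}+|\nabla\log W|\big)\Big). \tag{4.6}$$
By (E4) and (E5), a boundary integrand of size $\theta_\Omega e_\Omega$ on each shell is therefore admissible. If $n_Q$ is parallel to $q$, then $|T_xx|\lesssim p_x$, and even a boundary integrand of size $\theta_\Omega$ is admissible.

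### The remainder

**Lemma 4.7.** *The following quantity is admissible:*
$$\int_0^1\!\!\int_\Sigma W^{-\beta}\int\big(\mathcal R+2\gamma^2(z_y^2-\tilde z^2)\kappa''\big)\varphi\;\frac{dr}r .$$

*Proof.* The expression is linear in $\kappa''\varphi$, so we may replace this by $k''$ for a single shell. Fix a cell $Q$ of scale $t$ and a point $x\in\Sigma\cap\operatorname{supp}\zeta_Q$. Put $n=n_Q$, $h=\langle\xi,n\rangle$ and $J=n\times\cdot\,$, and write
$$\nu_y=cn+v,\qquad\nu_x=c'n+d,\qquad\xi=hn+\bar\xi,\qquad\text{with }v,d,\bar\xi\perp n .$$
By (4.4), $|h|\lesssim\tilde z+tp_y$. Let $f(\xi)=k(|\xi|^2)$.

*Step 1: Three moments.* Let $g$ be $t^2f$, or $t^3\partial_af$ for a unit vector $a\perp n$. Then $|g|+t|\nabla g|\lesssim1$ and $|\partial_ng|\lesssim|h|/t^2$. For a constant vector $a'\perp n$,
$$\operatorname{div}_{\hat\Sigma}(ga')=\partial_{a'}g-\langle v,a'\rangle\partial_\nu g,\qquad\operatorname{div}_{\hat\Sigma}(gn)=|v|^2\partial_ng-c\,\partial_vg .$$
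Integrating over the shell and using (1.4) and Lemma 3.5, we obtain
$$\Big|\int\partial_{a'}g\Big|\lesssim|a'|\int\Big(\frac{p_y}t\Big(\frac{|h|}t+p_y\Big)+|H|\Big),$$
$$\Big|\int c\,\partial_vg\Big|\lesssim\int\Big(\frac{p_y^2|h|}{t^2}+|H|\Big),\qquad\Big|\int c\,\partial_{Jv}g\Big|\lesssim tb_Q .$$
The terms with $H$ occur only in boundary cells. Below, the first moment is always multiplied by $O(p_x^2t^{-3})$, and the other two by $O(p_xt^{-3})$. The results are of the types (E1), (E3) and (E4).

*Step 2: Replacing $\nu_x$ by the frame.* Let
$$\mathcal R[a,a']=4k''\big(\langle\xi,T_ya\rangle\langle\xi,T_ya'\rangle-\tfrac12\langle T_ya,a'\rangle|T_y\xi|^2\big).$$
Then
$$\mathcal R-\mathcal R[n,n]=2c'\mathcal R[n,d]+\mathcal R[d,d]-|d|^2\mathcal R[n,n].$$
Substituting $z_y=ch+\langle v,\xi\rangle$ gives $\mathcal R[n,n]=O(t^{-4}p_y^2)$ and
$$\mathcal R[d,d]=\tfrac12(\partial_d^2-\partial_{Jd}^2)f+O\big(t^{-4}p_x^2p_y(|h|/t+p_y)\big),$$
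$$\mathcal R[n,d]=-\tfrac c2(\partial_v\partial_d-\partial_{Jv}\partial_{Jd})f+O\big(t^{-4}p_xp_y^2(|h|/t+p_y)\big).$$
By Step 1 the contribution of $\mathcal R-\mathcal R[n,n]$ is admissible.

Next let $\mathcal R'=4k''(\langle\xi,v\rangle^2-\frac12|v|^2|\bar\xi|^2)$. Expressing the projection of $\xi$ to the span of $n$ and $\nu_y$ in two ways, we find
$$\mathcal R[n,n]+2k''|v|^2z_y^2=\mathcal R'+2k''|v|^2h^2 .$$
Therefore
$$\mathcal R[n,n]+2k''\gamma^2(z_y^2-\tilde z^2)=\mathcal R'+2k''\big[(|v|^2-\gamma^2)(h^2-z_y^2)+\gamma^2(h^2-\tilde z^2)\big].$$
Since $\big||v|^2-\gamma^2\big|\lesssim p_x(p_x+p_y)$, the last term is of type (E1) by (4.4). It remains to treat $\sum_Q\zeta_Q\int\mathcal R'$.

*Step 3: Integrating by parts in $x$.* For $v\perp n$ let
$$Y_n(v)=\tfrac12(\partial_vf\;v-\partial_{Jv}f\;Jv)=2k'\big(\langle\xi,v\rangle v-\tfrac12|v|^2\bar\xi\big),\qquad U_Q(x)=\int Y_n(v)\,dy .$$
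The field $U_Q$ is perpendicular to $n$, satisfies $|U_Q|\lesssim\theta_\Omega e_\Omega^2/t$, and has Euclidean divergence $-\int\mathcal R'$. Its divergence along $\Sigma$ differs from this by $\langle\partial_{\nu_x}U_Q,d\rangle$, which is of type (E1).

We are thus left with $\sum_Q\int_\Sigma W^{-\beta}\zeta_Q\operatorname{div}_\Sigma U_Q$. Integrating by parts gives three terms.

The term where the derivative falls on $W^{-\beta}$ is of type (E5).

For the boundary term let $x\in\partial\Sigma$. On $B(x,t)$ the inversion agrees with the reflection across $x^\perp$ at $x$, up to relative errors $O(t)$. This reflection preserves $\pm n_Q$ up to $O(t)$. So the contributions of $y$ and $y^*$ to $\langle U_Q(x),x\rangle$ cancel up to $O(t^{-2}p_y)$. Hence $|\langle U_Q,x\rangle|\lesssim\theta_\Omega e_\Omega$, which is admissible by (4.6).

The third term is $\sum_{Q'}\langle\nabla\zeta_{Q'},U_{Q'}-U_Q\rangle$, where we may take any $Q$ with $\zeta_Q(x)>0$. Choose the sign of $n'=n_{Q'}$ so that $\langle n,n'\rangle\ge0$. Its component $d'$ perpendicular to $n$ satisfies $|d'|\lesssim\min(p_x,p_y)$. The component of $\nu_y$ perpendicular to $n'$ is
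$$v'=v-cd'+O(|d'|^2p_y)+O(|d'|p_y)\,n .$$
For a unit vector $a$ tangent at $x$ we have $|\langle a,n\rangle|\le p_x$. Hence
$$\langle Y_{n'}(v'),a\rangle=\langle Y_n(v-cd'),a\rangle+O\big(t^{-3}p_xp_y^2(|h|/t+p_x+p_y)\big).$$
Moreover
$$\langle Y_n(v-cd')-Y_n(v),a\rangle=-c\big(\partial_vf\,\langle d',a\rangle-\partial_{Jv}f\,\langle Jd',a\rangle\big)+c^2\langle Y_n(d'),a\rangle ,$$
and $c^2=1+O(p_y^2)$. Since $|\nabla\zeta_{Q'}|\lesssim1/t$, Step 1 shows that this term is admissible too. $\square$

### The main inequality

**Proposition 4.8.** *We have*
$$G\lesssim\int_\Sigma|A|^2+F+\mathcal A^{1+\eta}+\frac{\mathcal A}\eta .$$

*Proof.* Let $\mathcal Y(r)=\int_\Sigma XW^{-\beta}\ge0$. By dominated convergence $\mathcal Y(0+)\lesssim\int_\Sigma|A|^2$. We multiply the identity of Lemma 4.1 by $W^{-\beta}$ and integrate over $\Sigma$. Using Lemmas 4.2 and 4.7, we get
$$r\mathcal Y'=-\int_\Sigma W^{-\beta}\Big(2\tilde V+\beta\frac{XD}W-\beta\frac{|\nabla W|^2}W+\int\langle H,Z\rangle\Big)-\int_{\partial\Sigma}W^{-\beta}r\partial_rW+\mathcal E, \tag{4.9}$$
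where $\int_0^1\mathcal E\,dr/r$ is admissible. Two further errors have been placed in $\mathcal E$.

The first is $\beta C_1r^2X$, from the definition of $D$. It is of type (E1) because $p\ge t$.

The second is the error of Lemma 4.2. On each shell it is $\lesssim\theta_\Omega e_\Omega$ if $n_Q\perp q$, and $\lesssim\theta_\Omega$ if $n_Q\parallel q$. So it is admissible by (4.6).

*Step 1: The interior gain.* By 2.3.iii, 2.3.i and Cauchy–Schwarz,
$$|\nabla W|^2\le(2+C\epsilon_0^{1/2})XD+O(\mathcal Ar^{10}W).$$
We now estimate $\nabla W$ a second time, replacing $|z_y|$ by $\tilde z$ in 2.3.iii. By (4.4) this costs
$$C\sum(r/t)^{10}\theta_\Omega e_\Omega^2/t+O(\mathcal Ar^{10}),$$
where the sum is over the cells with $t\ge r$ and $\zeta_Q(x)>0$. By Cauchy–Schwarz, the square of this cost divided by $W$ is of type (E2), up to $O(\mathcal Ar^{10})$.

Since $\kappa'^2=\frac67\kappa\kappa''$, we have $\big(2\int\gamma\tilde z|\kappa'|\varphi\big)^2\le\frac{24}7\tilde VW$. Thus, up to admissible errors,
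$$\frac{|\nabla W|^2}W\le(1+\tfrac1{100})\tfrac{24}7\tilde V+C\epsilon_0\frac{XD}W .$$
In both estimates the constant $C$ multiplying $\epsilon_0$ or $\epsilon_0^{1/2}$ is independent of $\epsilon_0$.

Averaging the two estimates and taking $\epsilon_0$ small gives
$$2\tilde V+\beta\frac{XD}W-\beta\frac{|\nabla W|^2}W\ge c\Big(\tilde V+\frac{XD}W\Big)$$
up to admissible errors, with $c>0$ absolute. To see this, use the first estimate with weight $0.45$ and the second with weight $0.55$.

*Step 2: The reflected sheets.* For $y\in\Sigma^*$,
$$\langle H,Z\rangle=8|\kappa'|\varphi\,|y|^{-2}\langle y,\nu_y\rangle z_y+O(\gamma|\xi||\kappa'|\varphi).$$
On a boundary cell, $\nu_y$ is within $O(p_y)$ of being parallel or perpendicular to $y$. Hence
$$\langle y,\nu_y\rangle z_y=|y|^{-2}\langle y,\nu_y\rangle^2\langle\xi,y\rangle+O(tp_y).$$
The errors are of type (E4), and $\langle\xi,y\rangle\ge1-|x|$. So up to admissible errors this part of (4.9) yields an additional gain $cG_\partial$, where
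$$G_\partial=\int_0^1\!\!\int_\Sigma W^{-\beta}(1-|x|)\int_{\Sigma^*}\langle y,\nu_y\rangle^2|\kappa'|\varphi\;\frac{dr}r .$$

*Step 3: The boundary gain.* We have $W(x,1)\ge\mathcal A$, $W(x,0+)<1$ and $|\partial\Sigma|=2\mathcal A$. Therefore
$$\int_0^1\!\!\int_{\partial\Sigma}W^{-\beta}\partial_rW\,dr\ge\frac2\eta(\mathcal A^{1+\eta}-\mathcal A).$$
Integrating (4.9) and absorbing $\epsilon\tilde G$, we obtain
$$\tilde G+G_\partial\lesssim\int_\Sigma|A|^2+F+\Xi\mathcal A^{1+\eta}+\mathcal A/\eta .$$

*Step 4: Concentration near the boundary.* It is enough to prove $G_\partial\gtrsim\Xi^{5/4}\mathcal A^{1+\eta}$ when $\Xi$ is large. Let $d$ attain the maximum defining $\Xi$. Then $d\le\Xi^{-4/3}$ and $\mathcal A(d/2)\le2^{-3/4}\mathcal A(d)$.

Applying (1.3) to $(1-(1-|x|)/d)_+$ gives $\int_{|x|\ge1-d}|T_xx|^2\le2d\mathcal A$, which is much smaller than $\mathcal A(d)$. So the set
$$S=\{x\in\Sigma:\ d/2<1-|x|\le d,\ |T_xx|\le\tfrac12\}$$
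has area $\gtrsim\mathcal A(d)$.

Cover $S$ with bounded overlap by $O(d^{-2})$ balls $B_i$ of radius $3d$ centered on the sphere. Let $W_i$ be the value of $W(\cdot,d)$ at the center of $B_i$. By the maximality of $d$,
$$d^2\sum_iW_i\lesssim\sum_{j\ge0}2^{-10j}\mathcal A(2^jd)+\mathcal Ad^{10}\lesssim\mathcal A(d).$$
In $G_\partial$ keep only $r\in[d,2d]$, $x\in S\cap B_i$ and $y^*\in S\cap B_i$. The inequalities of Cauchy–Schwarz and Jensen give
$$G_\partial\gtrsim d^{-3}\sum_i|S\cap B_i|^2W_i^{-\beta}\gtrsim\frac{\mathcal A(d)^{1+\eta}}d\ge\Xi\,\mathcal A^{1+\eta}d^{-1/5}\ge\Xi^{5/4}\mathcal A^{1+\eta}. \qquad\square$$

## 5. Crossing pairs

We now bound $F$. For each level $R$ we smooth the tangent planes at the scale where the density reaches $R$. We then show that the energy of this single field controls the crossing pairs at all larger scales.

### The smoothed tangent planes

Let $0<R\le\mathcal A/2$, $x\in\hat\Sigma_0$ and $0<t\le\rho_0/2$. If $R<1$ we simply put $M=P_x$ and $f_R=1+|A|$.

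If $R\ge1$, let $\Phi(x,r)=1-\psi\big(e^{C_1r^2/2}W/2R\big)$. By 2.3.i this increases from $0$ to $1$ as $r$ goes from $0$ to $1$. It varies only on the set $\mathcal I=\{r:\ R\le e^{C_1r^2/2}W\le2R\}$. On $\mathcal I$ we have $W\approx R$, and
$$d\Phi\lesssim\frac DW\frac{dr}r,\qquad\int_{\mathcal I}\frac DW\frac{dr}r\lesssim1 .$$
We define
$$M_r=\frac1W\int\kappa\,\psi(|\xi|/t)\,P_y,\qquad M(x,t)=\int_0^1M_r\,d\Phi,\qquad f_R(x)^2=1+\int_{\mathcal I}\Big(\frac XW+1\Big)\frac DW\frac{dr}r .$$

In both cases let $\chi=\operatorname{tr}M\in[0,1]$ and $\varpi=t\partial_t\chi\ge0$. By 2.5.i,
$$\int_0^{\mathcal A/2}\eta R^{\eta-1}\int_{\hat\Sigma_0}f_R^2\;dR\lesssim\int_\Sigma|A|^2+\mathcal A^{1+\eta}+\eta\,G . \tag{5.1}$$
The factor $\eta$ in the last term is what makes the argument close.

We also need the majorant
$$\Theta(x,t)=\sup_{|x'|\le2,\ t'>0}\theta(x',t')\Big(1+\frac{t'+|x-x'|}t\Big)^{-50}.$$
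It is nondecreasing in $t$. It satisfies $\Theta\gtrsim\theta(x,t)$, $|\nabla_x\log\Theta|\le50/t$ and $t\partial_t\log\Theta\le50$.

**Lemma 5.2.** *With $f=f_R(x)$ the following hold.*

*(i). $|M-\chi P_x|+|t\partial_tM-\varpi P_x|\lesssim tf$.*

*(ii). $|\nabla M|\lesssim f$, where $\nabla$ is the tangential gradient in $x$.*

*(iii). $\displaystyle\int_{|\xi|\le\rho_0/2}\frac{\varpi(x,|\xi|)^2\,\gamma^2}{\Theta(x,|\xi|)\,|\xi|^4}\,dy\lesssim f^2$.*

*Proof.* We may assume $R\ge1$. Note that $\int(X/W)\,d\Phi\lesssim f^2$.

Since $\int_{|\xi|\le t}(r^2+s)\kappa\lesssim t^2W$, we have $\int_{|\xi|\le t}\gamma\kappa\lesssim t(XW)^{1/2}$. This gives (i).

Let $\varpi_r=W^{-1}\int_{t/2\le|\xi|\le t}\kappa$. This is bounded by a constant times each of $\min(1,t^2/r^2)$ and $t^2\theta(x,t)\kappa(t^2)/W$. So $\varpi_r^2\lesssim t^4\theta(x,t)|\kappa'(t^2)|/W$. As $\varpi\lesssim\int\varpi_r\,d\Phi$, this gives (iii).

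For (ii), an integration by parts in $r$ gives
$$\nabla M=\int\nabla M_r\,d\Phi-\int\partial_rM_r\,\nabla\Phi\,dr .$$
Let $k=\kappa\psi(|\xi|/t)$, and let $a$ be a unit vector tangent at $x$. Write $P_y=P_x+O(\gamma)$ and apply (1.4) to $ka$. This gives
$$\Big|\int\partial_ak\,P_y\Big|\lesssim\int\gamma(|\nabla k|+k)\lesssim(XW)^{1/2}+W .$$
Together with 2.3.iii we get $|\nabla M_r|\lesssim(X/W)^{1/2}+1$, which bounds the first term.

For the second term we claim that
$$|r\partial_rM_r|\lesssim(D/W)^{1/2}+\varpi_r .$$
Let $\mathcal L=-(2+\xi\cdot\nabla)$, so that $\mathcal L\kappa=r\partial_r\kappa$. For a radial function $g$ let $\Gamma[g]$ be the Jacobian matrix of $g\xi$. The operator $\Gamma$ commutes with $\mathcal L$. Applying (1.4) to the fields $g\,\xi_ie_j$ gives
$$\int gP_y=\int\Gamma[g]+O\Big(\int|g'||\xi||z_y|+|g||\xi|\Big).$$
Applying it to $g\xi$, for any function $g$, gives
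$$\int\mathcal Lg=O\Big(\int|z_y||\nabla g|+|\xi||g|\Big).$$
Use the first formula for $\mathcal Lk$ and the second for the entries of $\Gamma[k]$. The terms with a derivative on $\psi$ are $O(\varpi_rW)$. The others are $O((DW)^{1/2})$ by 2.3.ii. Since $|r\partial_rW|\lesssim D$, the claim follows.

On $\mathcal I$, the quantity $\varpi_r\le1$ is comparable to a fixed multiple of $\min((r/t)^{10},(t/r)^2)$. Hence $\int_{\mathcal I}\varpi_r^2\,dr/r\lesssim1$, and so $\int_{\mathcal I}|r\partial_rM_r|^2dr/r\lesssim1$. Finally, $\int|\nabla\Phi|^2dr/r\lesssim f^2$ by 2.3.iii. Cauchy–Schwarz completes the proof. $\square$

### A Hardy inequality for pairs

**Lemma 5.3.** *Let $\Lambda\ge1$. Let $\mathcal C_R$ be the set of pairs $(x,y)$ with*
$$|x|\le\tfrac98,\qquad|\xi|\le\tfrac14\rho_0,\qquad|z_x|\le2\Lambda\gamma|\xi|,\qquad\chi(x,|\xi|)\ge\tfrac12,\qquad\chi(y,|\xi|)\ge\tfrac12 .$$
*Then*
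$$\iint_{\mathcal C_R}\frac{\gamma^4}{\Theta(x,|\xi|)\,|\xi|^4}\le C_\Lambda\int_{\hat\Sigma_0}f_R^2 .$$

*Proof.* In this proof $t=|\xi|$, constants may depend on $\Lambda$, and $f_x=f_R(x)\ge1$.

Let $\lambda_x$ be the difference of the two largest eigenvalues of $M(x,t)$. Where $\lambda_x>0$, let $a$ be a unit eigenvector for the largest one. Define $\lambda_y$ and $b$ in the same way at $y$. By Lemma 5.2 and first order perturbation theory,
$$|\lambda_x-\chi|+\lambda_x|a\times\nu_x|+t|\nabla\lambda_x|+t\lambda_x|\nabla a|+\lambda_x^2|t\partial_ta|\lesssim tf_x,\qquad|t\partial_t\lambda_x|\lesssim\varpi_x+tf_x . \tag{5.4}$$

*Step 1: A vector field on $\hat\Sigma\times\hat\Sigma$.* Put
$$\Gamma=|a\times b|,\qquad h_0=\Gamma^4\,\psi\Big(\frac{|\langle\xi,a\rangle|}{16\Lambda\Gamma t}\Big)^4,$$
$$Z_1=\xi-\langle\xi,a\rangle a+\frac{\langle\xi,a\rangle\langle a,b\rangle}{\Gamma^2}\big(b-\langle a,b\rangle a\big),\qquad Z_2=Z_1-\xi .$$
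These do not depend on the signs of $a$ and $b$. We have $Z_1\perp a$ and $Z_2\perp b$. On the support of $h_0$,
$$|Z_i|\lesssim t,\qquad t|\partial_\xi(h_0Z_i)|+|\partial_{a,b}(h_0Z_i)|\lesssim t\,h_0^{3/4}.$$

Let $\vartheta(x)$ be a cutoff equal to $1$ for $|x|\le\frac98$ and to $0$ for $|x|\ge\frac54$. For a large constant $L$ let
$$\mathbf h=\vartheta(x)^4\,\psi(2t/\rho_0)^4\,\lambda_x^8\lambda_y^8\,h_0,\qquad\Psi=\frac1{\Theta(x,Lt)\,t^4}.$$
We apply (1.4) in $x$ to $\Psi\mathbf hZ_1$ and in $y$ to $\Psi\mathbf hZ_2$, and add the results.

There is no contribution from the diagonal. Indeed, $\hat\Sigma$ is embedded and $f_R$ is bounded, so $\mathbf h=O(t^4)$ with a constant depending on $\Sigma$.

*Step 2: Its divergence.* First differentiate in $\xi$ only, freezing $a,b,\lambda_x,\lambda_y$ and the two cutoffs. Take the traces over $a^\perp$ and $b^\perp$ in place of the tangent planes. Since $Z_1\perp a$ and $Z_2\perp b$, these traces are full divergences. Since $h_0$ is homogeneous of degree zero in $\xi$, their sum is
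$$-\operatorname{div}_\xi(\Psi\mathbf h\,\xi)=-(3\Psi+t\partial_t\Psi)\,\mathbf h\ge\Psi\mathbf h .$$

Differentiating $\Theta$ in its first argument costs at most $CL^{-1}\Psi\mathbf h$. We fix $L$ so that this is at most $\frac14\Psi\mathbf h$.

The remaining terms come from the change of planes, from $H$, from the cutoffs, and from the derivatives of $a,b,\lambda_x,\lambda_y$. By (5.4) we have $\lambda_x\lambda_y\Gamma\lesssim\gamma+tf_x+tf_y$, and all these terms are $\lesssim\Psi\mathbf h^{3/4}g$, where
$$g=t(f_x+f_y)+(\varpi_x+\varpi_y)\gamma .$$
As $\mathbf h\le1$, Young's inequality gives
$$\iint\Psi\mathbf h\lesssim\iint\Psi\min(g,g^4),$$
where the integral on the right is over $|x|\le\frac54$ and $t\le\rho_0/2$.

*Step 3: Conclusion.* We have $\Theta(x,Lt)\approx\Theta(x,t)\approx\Theta(y,t)$ and $|\hat\Sigma\cap B(x,t)|\lesssim t^2\Theta(x,t)$. Summing over dyadic values of $t$,
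$$\int\Psi\min\big(tf_x,(tf_x)^4\big)\,dy\lesssim f_x^2 .$$
The terms with $\varpi$ are bounded by 5.2.iii, and the terms at $y$ are symmetric. So $\iint\Psi\mathbf h\lesssim\int_{\hat\Sigma_0}f_R^2$.

Finally take a pair in $\mathcal C_R$. If $t(f_x+f_y)\le c\gamma$ with $c$ small, then (5.4) gives $\lambda_x,\lambda_y\ge\frac14$, $\Gamma\ge\gamma/2$ and $h_0=\Gamma^4$. So in every case
$$\gamma^4\lesssim\mathbf h+\min\big(1,t(f_x+f_y)\big)^4 ,$$
and the lemma follows. $\square$

### The estimate of the error

**Proposition 5.5.** *For every $\epsilon>0$ there are $\eta_\epsilon>0$ and $C_\epsilon$ such that for $\eta\le\eta_\epsilon$,*
$$F\le\epsilon\,G+C_\epsilon\Big(\int_\Sigma|A|^2+\mathcal A^{1+\eta}\Big).$$

*Proof.* *Step 1: Reduction to doubling cells.* For a cell $Q$ choose $t_*=2^jt$, with $j\ge8$, maximizing $\theta(q,t_*)/t_*^{50}$.

If $t_*>t_0$, then $\theta_Q\lesssim\mathcal At^{50}$. Since $F_Q\lesssim\mathcal A^\eta\theta_Q$, such cells contribute $\lesssim\mathcal A^{1+\eta}$ in total.

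Otherwise take a cell $Q_*$ of scale $t_*$ whose center is within $t_*$ of $q$. Then $Q^+\subset Q_*^+$ and $\theta_Q\lesssim\theta_*(t/t_*)^{50}$. Moreover $Q_*$ is *doubling*, by which we mean that
$$\theta(q_*,t')\lesssim\theta_*(t'/t_*)^{50}\qquad\text{for all }t'\ge t_* .$$

By (3.2) we have $\theta_Qe_Q^{7/2}\lesssim(t_*/t)^2\theta_*e_*^{7/2}$. Also $(t/t_*)^{10}W_{Q_*}\lesssim W_Q\lesssim W_{Q_*}$, which gives
$$w_Q\theta_Q^{6/7}\lesssim(t/t_*)^{15}\,w_*\theta_*^{6/7}.$$
So $F_Q\lesssim(t/t_*)^{12}F_{Q_*}$. There are $O((t_*/t)^3)$ cells of scale $t$ for each $Q_*$. It is therefore enough to sum over doubling cells.

*Step 2: Splitting the pairs.* Let $Q$ be doubling, and let $\mu$ be the normalized area measure on $Q^+$. For $x\in Q^+$ we have $\Theta(x,400t)\lesssim\theta_Q$. Hence $w(x,t)\gtrsim w_Q$ by 3.4.ii.

Averaging (3.2) over $n=\nu_x$ gives $e_Q^{7/2}\lesssim t^{7/2}+\iint\gamma^{7/2}d\mu\,d\mu$. Since $\mu(B(x,\sigma t))\lesssim\sigma^2$, the pairs with $|\xi|\le\sigma t$ contribute $\lesssim\sigma^2e_Q^{7/2}$. We fix a small absolute $\sigma$ and absorb them.

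For a small $\epsilon_1>0$ let
$$r_1=\frac{\epsilon_1t}{1+\rho_Q},\qquad E=\big\{x\in Q^+:\ W(x,r_1)\le C_2(r_1/t)^{10}W_Q\big\}.$$
For $r\le r_1$, the part of $W(x,r)$ which does not come from $\{|\xi|\le\sigma t/2\}$ is $\lesssim(r/t)^{10}W_Q$. Recall that $W/r^{10}$ is nonincreasing. We can therefore fix an absolute $C_2$ so that this part is at most $W(x,r)/2$ whenever $x\notin E$ and $r\le r_1$.

Covering $E$ by balls of radius $r_1$ gives $\mu(E)\lesssim(r_1/t)^9\rho_Q\lesssim\epsilon_1$.

For $x\in E$ we have $W(x,\tau)\le C_2(\tau/t)^{10}W_Q$ for all $\tau\ge r_1$. So $W(x,\tau)\le W(x,t)/2$ when $\tau$ is a small fixed multiple of $t$. Integrating $r\partial_rW\le D$ from $\tau$ to $t$ shows that $D(x,t)\gtrsim W(x,t)$ on $E$.

Let $\Lambda\ge\Lambda_0$. We split the pairs with $|\xi|\ge\sigma t$ into four classes.

(a) $x\in E$ or $y\in E$.

(b) $|z_x|\ge\Lambda|\xi|(\gamma+|\xi|)$.

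(c) $\gamma\le|\xi|$.

(d) All the other pairs.

By Hölder's inequality,
$$e_Q^4\lesssim t^4+\epsilon_1^{1/7}\iint\gamma^2\mathbf 1_E(x)\,d\mu\,d\mu+\Lambda^{-2}\iint_{(b)}\frac{\gamma^2z_x^2}{t^2}\,d\mu\,d\mu+\iint_{(d)}\gamma^4\,d\mu\,d\mu .$$
We multiply by $w_Q\theta_Q^2$ and sum over the doubling cells. The first term gives $\lesssim\mathcal A^{1+\eta}$. By 2.5.ii and 2.5.iii, the next two give $\lesssim(\epsilon_1^{1/7}+\Lambda^{-2})G$. We fix $\epsilon_1$ and $\Lambda$ so that they contribute at most $\epsilon G/2$.

*Step 3: The crossing pairs.* Let $R_Q=\frac12C_2(r_1/t)^{10}W_Q$, which is at most $\mathcal A/2$ when $\epsilon_1$ is small. If $R\le R_Q$ and $x\notin E$, then $W(x,r_1)\ge2R$. So $d\Phi$ is supported in $\{r\le r_1\}$, and the choice of $C_2$ gives $\chi(x,t')\ge\frac12$ for $t'\ge\sigma t$. For $R<1$ this holds trivially.

Thus the pairs in (d) belong to $\mathcal C_R$ for every $R\le R_Q$. If $\eta$ is small in terms of $\epsilon_1$, then
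$$w_Q\theta_Q\lesssim W_Q^\eta(1+\rho_Q)^{-1/2}\lesssim R_Q^\eta=\int_0^{R_Q}\eta R^{\eta-1}dR .$$
Each pair occurs for boundedly many cells, because $|\xi|\approx t$. So the total contribution of (d) is
$$\lesssim\int_0^{\mathcal A/2}\eta R^{\eta-1}\iint_{\mathcal C_R}\frac{\gamma^4}{\Theta(x,|\xi|)|\xi|^4}\;dR\le C_\Lambda\Big(\int_\Sigma|A|^2+\mathcal A^{1+\eta}+\eta G\Big),$$
by Lemma 5.3 and (5.1). Taking $\eta$ small in terms of $\Lambda$ and $\epsilon$ completes the proof. $\square$

## 6. The main theorem

**Theorem 6.1.** *There are absolute constants $\eta>0$ and $C$ such that every compact, properly embedded free boundary minimal surface $\Sigma\subset\mathbb B^3$ satisfies*
$$\operatorname{area}(\Sigma)^{1+\eta}\le C\Big(1+\int_\Sigma|A|^2\Big).$$

*Proof.* We combine Propositions 4.8 and 5.5, with $\epsilon$ a small absolute constant. Since $G$ is finite, we can absorb $\epsilon G$. For all small $\eta$ this gives
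$$\frac{\mathcal A^{1+\eta}}\eta\le G\le C_3\Big(\int_\Sigma|A|^2+\mathcal A^{1+\eta}+\frac{\mathcal A}\eta\Big),$$
where $C_3$ does not depend on $\eta$. Now fix $\eta$ small enough that also $\eta\le1/(2C_3)$. Then
$$\mathcal A^{1+\eta}\le\int_\Sigma|A|^2+2C_3\mathcal A ,$$
and the theorem follows by Young's inequality. $\square$

*Proof of Theorem 1.1.* The boundary of $\Sigma$ has geodesic curvature $1$ and length $2\mathcal A$. By the Gauss–Bonnet theorem,
$$\int_\Sigma|A|^2=4\mathcal A+4\pi(2g+b-2).$$
Theorem 6.1 then gives $\mathcal A^{1+\eta}\le C(g+b)$, and we take $\delta=\eta/(1+\eta)$. $\square$

*Proof of Corollary 1.2.* The Morse index is at least $1$, and it is at least $(2g+b-1)/3$ by [ACS] and [Sa]. This gives (i).

The coordinate functions are Steklov eigenfunctions with eigenvalue $1$, so $\sigma_1|\partial\Sigma|\le2\mathcal A$. By [CGR] there are surfaces with connected boundary, of any large genus $g$, for which $\sigma_1$ times the boundary length is at least $cg$. This gives (ii). $\square$
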